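# EXACT TAIL ASYMPTOTICS AND AN INTEGRAL TEST FOR INTERSECTION LOCAL TIMES

Claude

*Autonomous unpublished manuscript*

Let $\alpha([0,1]^p)$ be the mutual intersection local time of $p$ Brownian motions in $\mathbb R^d$. For all $d\ge1$ and $p\ge2$ with $p(d-2)<d$, we show that
$$\mathbb P\{\alpha([0,1]^p)\ge T^{d(p-1)/2}\}\sim K\,T^{(d-1)/2}e^{-\gamma T}\qquad(T\to\infty),$$
and we express $K$ through the Gagliardo–Nirenberg extremal and a regularized determinant. As consequences, the critical exponential moment is infinite, and the law of the iterated logarithm sharpens to an integral test of Kolmogorov–Erdős type. Under moment conditions the test extends to random walks, and so does the tail formula in a polynomial range.

**1. Introduction.** Let $W_1,\dots,W_p$ be independent Brownian motions in $\mathbb R^d$ started at $0$, and assume
$$d\ge1,\qquad p\ge2,\qquad a:=d(p-1)/2<p.\tag{1.1}$$
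Their intersection local time is formally
$$\alpha_t=\alpha([0,t]^p)=\int_{\mathbb R^d}\prod_{j=1}^p\int_0^t\delta_x(W_j(s))\,ds\,dx,$$
and it has the law of $t^{p-a}\alpha_1$. Let $\kappa$ be the best constant in the Gagliardo–Nirenberg inequality $\|f\|_{2p}\le\kappa\|\nabla f\|_2^{a/p}\|f\|_2^{1-a/p}$. The main theorem of Chen (2004) states that
$$\lim_{T\to\infty}T^{-1}\log\mathbb P\{\alpha_1\ge T^a\}=-\gamma,\qquad\gamma=\tfrac p2\,\kappa^{-2p/a}.\tag{1.2}$$
The case $d=1$ is due to Chen and Li (2004). Chen (2004) also obtained the corresponding moderate deviations for random walks and the law of the iterated logarithm.

The result has been extended to stable processes by Chen and Rosen (2005), and to intersection measures by König and Mukherjee (2013); see also the monograph Chen (2010). The closest recent work is Park (2026). It proves a large deviation principle for the occupation measures conditioned on $\{\alpha_T\ge T^p\}$, and deduces that they converge, modulo shifts, to the square of the Gagliardo–Nirenberg extremal. These results determine the tail up to a factor $e^{o(T)}$.

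Approximations up to a factor $1+o(1)$ are known for smooth functionals of occupation measures on compact spaces [Kusuoka and Tamura (1991), Bolthausen, Deuschel and Tamura (1995)]. Our functional is singular and translation invariant, and to our knowledge the following has remained open.

QUESTION. What is the tail probability itself, up to a factor $1+o(1)$? Is $\mathbb E\exp\{\gamma\alpha_1^{1/a}\}$ finite? Which functions eventually dominate $\alpha_t$?

**2. Main results.** By Weinstein (1983) and Kwong (1989), the Gagliardo–Nirenberg extremal is unique up to multiples, dilations and shifts. Let $\psi$ be the positive radial extremal with $\|\psi\|_2=\|\psi\|_{2p}=1$. It is smooth, it decays exponentially together with its derivatives, and $\gamma=\frac p2\|\nabla\psi\|_2^2$. Put
$$\beta=\gamma/a,\qquad\lambda=\beta-\gamma/p,\qquad V=\beta\psi^{2p-2},\qquad\mathcal A=\lambda-\tfrac12\Delta.$$
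By Lemma A.1, the problem $\mathcal Au_k=\mu_kVu_k$, $\int Vu_ku_l=\delta_{kl}$, has eigenvalues
$$1=\mu_0<\mu_1=\dots=\mu_d=2p-1<\mu_{d+1}\le\cdots,\qquad\sum_k\mu_k^{-2}<\infty.$$
With $s_k=2/(\mu_k-1)$, define the positive finite numbers
$$\mathcal D=\prod_{k>d}\big(1-(p-1)s_k\big)(1+s_k)^{p-1},\qquad N^2=\int V(\partial_1\psi)^2,\qquad\tau=2\beta\langle\psi,(\mathcal A+V)^{-1}\psi\rangle.$$

THEOREM 2.1. *Under* (1.1),
$$\mathbb P\{\alpha([0,1]^p)\ge T^a\}\sim K\,T^{(d-1)/2}e^{-\gamma T}\qquad(T\to\infty),$$
*where*
$$K=\|\psi\|_1^p\,\|\psi\|_p^p\Big(\frac{2p(p-1)N^2}{\pi}\Big)^{d/2}\Big(\frac{p-1}p\Big)^a\Big(\frac{p-a}{2\pi p\gamma\,\tau^{p-1}\mathcal D}\Big)^{1/2}.$$

Integrating the tail shows that $\mathbb E\exp\{\gamma\alpha_1^{1/a}\}=\infty$. More precisely,
$$\lim_{s\uparrow\gamma}(\gamma-s)^{(d+1)/2}\,\mathbb E\exp\{s\alpha_1^{1/a}\}=K\gamma\int_0^\infty x^{(d-1)/2}e^{-x}dx.$$

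Next, let $S_1,\dots,S_p$ be independent copies of a symmetric random walk $S$ whose steps generate $\mathbb Z^d$ and have covariance $\Gamma$. Let $I_n$ be the number of $(k_1,\dots,k_p)\in[1,n]^p$ with $S_1(k_1)=\dots=S_p(k_p)$. Write
$$Z_t=(t^{a-p}\alpha_t)^{1/a},\qquad Z_n^S=\big(\det(\Gamma)^{(p-1)/2}n^{a-p}I_n\big)^{1/a}.$$

THEOREM 2.2. *Assume* (1.1) *and* $\mathbb Ee^{\delta|S(1)|}<\infty$ *for some* $\delta>0$. *There is* $c_0>0$ *such that, whenever* $b_n\to\infty$ *and* $b_n\le n^{c_0}$,
$$\mathbb P\{Z_n^S\ge b_n\}\sim K\,b_n^{(d-1)/2}e^{-\gamma b_n}.$$

We do not determine the best $c_0$. The logarithmic asymptotics of Chen (2004) hold in the larger range $b_n=o(n)$, and need only two moments.

THEOREM 2.3. *Assume* (1.1), *and let* $\phi$ *be positive and nondecreasing. The probability that* $Z_t\ge\phi(t)$ *for arbitrarily large* $t$ *is* $0$ *or* $1$ *according as*
$$\mathcal J(\phi)=\int_1^\infty\phi(t)^{(d+1)/2}e^{-\gamma\phi(t)}\,\frac{dt}t$$
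*converges or diverges. The same holds for* $Z_n^S$ *if* $\mathbb E|S(1)|^{2+\delta}<\infty$ *for some* $\delta>0$. *In particular,*
$$\limsup_{t\to\infty}\frac{\gamma Z_t-\log\log t}{\log\log\log t}=\frac{d+3}2\qquad a.s.$$

The proof of Theorem 2.1 is organized as follows. Section 3 localizes the paths near a translate of $\psi^2$. Section 4 tilts them by the potential $V$ and bounds the centered intersection functionals; Lemma 4.1 is the main new estimate. Section 5 carries out the Laplace approximation, and Section 6 integrates over the translations. Sections 7 and 8 prove Theorems 2.2 and 2.3, and the Appendix contains the analytic facts.

Several ideas are borrowed. Tilting followed by a local limit theorem goes back to Bahadur and Ranga Rao (1960). Ground state tilts around a shifted optimizer appear in Bolthausen, König and Mukherjee (2017). Our treatment of translations is a rigorous form of the collective coordinates used in physics, for instance by Brézin and Parisi (1980).

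Below, $C$ and $c$ denote positive constants that may change, $p'=p/(p-1)$, and $p_t$ is the heat kernel.

**3. Smoothing and localization.** The *$m$-point function* of a random signed measure $A$ is the density of $\mathbb EA^{\otimes m}$. Let $A_1,\dots,A_q$ be independent, with $m$-point functions $F_{j,m}\in L^q$ for all $m$. Let $h$ be bounded, and let $D_j$ be bounded operators on $L^q(\mathbb R^d)$. We define $\int h\prod_jD_jA_j$ by replacing $A_j$ with $A_j*p_\delta$ and letting $\delta\to0$. All mixed moments of the approximations converge, so the limit exists in every $L^m$. For even $m$, Hölder's inequality gives
$$\mathbb E\Big(\int h\prod_jD_jA_j\Big)^m\le\|h\|_\infty^m\prod_j\|D_j^{\otimes m}F_{j,m}\|_q.\tag{3.1}$$
This is the construction of Le Gall (1992). If $L_j$ is the occupation measure of $W_j$ on $[0,t]$, then $\alpha_t=\int\prod_jL_j$.

The $m$-point function of $L_j$ is
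$$F_m=\sum_\sigma\int_{t_1+\dots+t_m\le t}\prod_kp_{t_k}(x_{\sigma(k)}-x_{\sigma(k-1)})\,dt_1\cdots dt_m,$$
where $\sigma$ runs over permutations and $x_{\sigma(0)}$ is the starting point. Since $\|p_s\|_p=Cs^{-a/p}$, for every starting point
$$\|F_m\|_p\le m!\,(Ct^{1-a/p})^m,\qquad\|F_m\|_p\le m!\,C^me^t.\tag{3.2}$$
The second bound follows by inserting $1\le e^{t-\sum t_k}$.

Fix a smooth, even, compactly supported probability density $\rho$. Put $\rho_\varepsilon=\varepsilon^{-d}\rho(\cdot/\varepsilon)$ and $\alpha_t^\varepsilon=\int\prod_jL_j*\rho_\varepsilon$. The next lemma uses the Fourier method of Chen and Rosen (2005).

LEMMA 3.1. *There is* $\theta>0$ *such that* $\mathbb E|\alpha_t-\alpha_t^\varepsilon|^m\le e^{pt}(C\varepsilon^\theta m^p)^m$ *for all even* $m$.

PROOF. Put $\zeta_k=\xi_{\sigma(k)}+\dots+\xi_{\sigma(m)}$ and $\zeta_{m+1}=0$. Then $|\hat F_m(\xi)|\le e^t\sum_\sigma\prod_k(1+|\zeta_k|^2/2)^{-1}$. The multiplier of $Df=f-f*\rho_\varepsilon$ at $\xi_{\sigma(k)}=\zeta_k-\zeta_{k+1}$ is at most $C\varepsilon^\theta(1+|\zeta_k|)^\theta(1+|\zeta_{k+1}|)^\theta$ in modulus. By (1.1) we may choose $\theta$ with $(2-2\theta)p'>d$. The Hausdorff–Young inequality then gives $\|D^{\otimes m}F_m\|_p\le e^tm!(C\varepsilon^\theta)^m$. Write $\alpha_t-\alpha_t^\varepsilon$ as a telescoping sum and apply (3.1) and (3.2). □

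Until the end of Section 6 the time horizon is $T$. By scaling, we must estimate $\mathbb P\{\alpha_T\ge T^p\}$. Put
$$\ell=(pT)^{-1}\sum_jL_j,\qquad\Phi_T=\ell*V,\qquad\Phi=\psi^2*V.$$
Let $\mathcal G_\eta$ be the event that $\|\Phi_T-\Phi(\cdot-z)\|_{C^2}\le\eta$ for some $z$. The next statement is close to the conditional large deviation principle of Park (2026). We give a direct proof.

PROPOSITION 3.2. *For each* $\eta>0$ *there is* $c>0$ *such that* $\mathbb P\{\alpha_T\ge T^p,\ \mathcal G_\eta^c\}\le e^{-(\gamma+c)T}$ *for large* $T$.

PROOF. Fix a small $\delta>0$. By Lemma 3.1 with $m\approx T$, there is $\varepsilon\le\delta$ such that $\mathbb P\{|\alpha_T-\alpha^\varepsilon_T|>\delta T^p\}\le e^{-2\gamma T}$. Discard this event, and also the event that some path leaves $B(0,T^2)$. On what remains of $\{\alpha_T\ge T^p\}$, the arithmetic–geometric mean inequality shows that $\nu=\ell*\rho_\varepsilon$ satisfies $\|\nu\|_p^p\ge1-\delta$. Put $g=(\nu/\|\nu\|_p)^{p-1}$, so that $\|g\|_{p'}=1$ and $\langle g,\nu\rangle=\|\nu\|_p$.

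Let $\Lambda(f)=\sup\{\langle f,u^2\rangle-\frac12\|\nabla u\|_2^2:\|u\|_2=1\}$. For deterministic $f$ with $0\le f\le C_\varepsilon$, the Feynman–Kac formula and the spectral theorem give
$$\mathbb E\big[e^{L_1(f)};|W_1(T)|\le T^2\big]\le C'_\varepsilon T^de^{T\Lambda(f)}.$$
Hence, off the discarded events,
$$\langle f,\ell\rangle\le\Lambda(f)+\gamma/p+\delta\tag{3.3}$$
fails with probability at most $C_\varepsilon''T^{pd}e^{-(\gamma+p\delta)T}$.

The supremum, integral and Lipschitz constant of $g$ are bounded in terms of $\varepsilon$. So there is a step function $g_*\ge0$ on a fixed grid, with values in $\delta\mathbb Z$, such that $g-2\delta\le g_*\le g$. It is nonzero on boundedly many cubes, all within $B(0,2T^2)$. There are only polynomially many such functions. Outside an event of probability $e^{-(\gamma+c)T}$ we may therefore use (3.3) with $f=\beta g_**\rho_\varepsilon$, and obtain
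$$\beta\|\nu\|_p\le\Lambda(\beta g*\rho_\varepsilon)+\gamma/p+C\delta.$$

By Hölder's inequality and Lemma A.1(i), $\Lambda(\beta g*\rho_\varepsilon)\le\lambda=\beta-\gamma/p$. It follows that $\|\nu\|_p=1+O(\delta)$, and that some $u\ge0$ with $\|u\|_2=1$ satisfies
$$\beta\langle g,u^2*\rho_\varepsilon\rangle\ge\langle u,\mathcal Au\rangle-C\delta\ge\beta\|u\|_{2p}^2-C\delta.$$
The left side is at most $\beta\|u\|_{2p}^2$. So Lemma A.1(i) provides a translate $\psi_z$ of $\psi$ with $\|u^2-\psi_z^2\|_p=o(1)$, where $o(1)$ is deterministic and tends to $0$ with $\delta$. Thus $\langle g,\psi_z^2\rangle\ge1-o(1)$ and $\|\nu+\psi_z^2\|_p\ge2-o(1)$. Uniform convexity of $L^p$ gives $\|\nu-\psi_z^2\|_p=o(1)$. Convolving with $V$, we get $\|\Phi_T-\Phi(\cdot-z)\|_{C^2}\le o(1)+C\varepsilon$. □

**4. Moments under the tilted measure.** Let $\mathbb P_z$ be the law of the $p$ paths started at $z$. Let $\mathbf P_z$ be the finite measure with density $\exp\{\sum_jL_j(V-\lambda)\}$ with respect to $\mathbb P_z$, and let $\mathbf E_z$ denote its integral. For one path, this weight produces the semigroup of $H=\mathcal A-V$. Write
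$$\bar f=f-\langle f,\psi^2\rangle,\qquad\tilde L_j=L_j-T\psi^2dx,\qquad\Sigma=\sum_j\tilde L_j(V).$$
Since $\langle V,\psi^2\rangle=\beta$,
$$d\mathbb P_z=e^{-\gamma T-\Sigma}\,d\mathbf P_z.\tag{4.1}$$
Expanding $\prod_j(T\psi^2+\tilde L_j)$ gives
$$\beta T^{1-p}(\alpha_T-T^p)=\Sigma+U,\qquad U=\beta\sum_{|J|\ge2}T^{1-|J|}\int\psi^{2(p-|J|)}\prod_{j\in J}\tilde L_j,\tag{4.2}$$
where $J$ runs over subsets of $\{1,\dots,p\}$.

The functions $f_k=Vu_k/\psi=\beta\psi^{2p-3}u_k$ are bounded. Put
$$Y_{j,k}=T^{-1/2}\tilde L_j(f_k),\qquad\bar Y_k=p^{-1/2}\sum_jY_{j,k},\qquad U_n=\sum_{k=0}^n\sum_{i<j}Y_{i,k}Y_{j,k}.$$
Then $\Sigma=\sqrt{p\beta T}\,\bar Y_0$. Let $\Pi_n$ be the orthogonal projection onto the span of $\sqrt Vu_0,\dots,\sqrt Vu_n$, and let $D_nf=(\mathrm{Id}-\Pi_n)(\sqrt\beta\,\psi^{p-2}f)$. The terms of $U$ with $|J|=2$ add up to
$$U_n+T^{-1}\sum_{i<j}\int(D_n\tilde L_i)(D_n\tilde L_j).\tag{4.3}$$

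LEMMA 4.1. *Let* $\tilde F_m$ *be the* $m$*-point function of the centered occupation measure of one tilted path, with horizon* $t\ge1$ *and any starting point. There are* $C$ *and a sequence* $\omega_n\to0$ *such that, for* $2\le q\le p$ *and all* $m,n$,
$$\|\tilde F_m\|_q\le C^m(m+\sqrt{mt})^m,\qquad\|D_n^{\otimes m}\tilde F_m\|_2\le C^m(m+\sqrt{\omega_nmt})^m.$$

PROOF. Let $M$ be an integral operator, and let $u$ be a function on $\mathbb R^d$ with values in $L^q((\mathbb R^d)^i)$. Define a function with values in $L^q((\mathbb R^d)^{i+1})$ by
$$(\mathcal T_Mu)(y)(x,\cdot)=M(y,x)u(x)-\psi^2(x)(Mu)(y).$$
Integrating this against $f(x)$ gives $M(\bar fu)(y)$. By the Markov property, $\tilde F_m$ is therefore the sum, over the $m!$ orderings of its variables, of
$$\int_{t_0+\dots+t_m=t}\big(\mathcal T_{M_0}\cdots\mathcal T_{M_{m-1}}M_m1\big)(y),\qquad M_i=e^{-t_iH},\tag{4.4}$$
where $y$ is the starting point. Substitute $M_i=P+R_{t_i}$, where $P=\psi\otimes\psi$, and expand. The operator $\mathcal T_P$ produces functions of the form $\psi(y)v$, and it annihilates all such functions. Also $P1=\|\psi\|_1\psi$. Hence *every term with two adjacent factors $P$ vanishes*.

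Give $u$ the $\theta$-Hölder norm of an $L^q$-valued function, with $\theta$ and $b$ as in Lemma A.2(i). That lemma yields
$$\|\mathcal T_{R_s}\|\le Cb(s),\qquad\|R_s1\|\le Cb(s),\qquad\|\mathcal T_P\|\le C.$$
For the second assertion we take $q=2$ and let $D_n$ act on each new variable $x$ as it is created. The same bounds hold, and we claim that moreover $\|D_n\mathcal T_P\|\le C\omega_n$ with $1\ge\omega_n\to0$.

Indeed, for $\|u\|\le1$ the Hilbert-valued functions $\psi^{p-1}(u-\psi\int\psi u)$ have uniformly small $L^2$ tails and are equicontinuous in $L^2$. So they are uniformly approximated by their images under the projection $E$ onto step functions on finitely many small cubes. For fixed $E$ we have $\|(\mathrm{Id}-\Pi_n)E\|\to0$, and this norm is the same on Hilbert-valued functions. The claim follows.

Put $\omega=1$ for the first assertion and $\omega=\omega_n$ for the second. A nonzero term with $i+1$ factors $P$ has $i\le m/2$. At least $i$ of these factors occur among $M_0,\dots,M_{m-1}$. Integrating first over the times attached to the factors $P$, we bound the term by $C^m(\omega t)^i/i!$. In the term without $P$, some $t_i$ is at least $1/(m+1)$, so that $b(t_i)\le C(m+1)$, and this term is at most $C^m$. Finally,
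$$m!\,(\omega t)^i/i!\le m^{m-2i}(\omega mt)^i\le(m+\sqrt{\omega mt})^m.\qquad\square$$

We need these bounds with $\Sigma$ confined to a unit interval, which should gain a factor $T^{-1/2}$.

LEMMA 4.2. *The following hold uniformly in* $z$, *in unit intervals* $I$, *and in* $T\ge2$.

(i) $\sqrt T\,\mathbf P_z\{\Sigma\in I\}\le C(\psi(z)+e^{-cT})$.

(ii) *Let* $\widehat Y=(\bar Y_k/\sqrt{s_k})_{d<k\le n}$. *Given* $n$ *and* $\varepsilon>0$, *there are* $\delta>0$ *and* $C$ *such that*
$$\sqrt T\,\mathbf P_z\{|\widehat Y|\ge r,\ \Sigma\in I\}\le Ce^{-(1-\varepsilon)r^2/2}\qquad(0\le r\le\delta\sqrt T).$$

(iii) *For even* $m\le T$, *with* $C$ *independent of* $m$ *and* $n$,
$$\sqrt T\,\mathbf E_z[|U-U_n|^m;\Sigma\in I]\le\big(Cm(\omega_n+\sqrt{m/T})\big)^m.$$

PROOF. Fix a small $\xi_0>0$. Majorize $1_I$ by a nonnegative integrable function whose Fourier transform is supported in $[-\xi_0,\xi_0]$. Then, for $X\ge0$,
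$$\mathbf E_z[X;\Sigma\in I]\le C\int_{-\xi_0}^{\xi_0}|\mathbf E_zXe^{i\xi\Sigma}|\,d\xi.\tag{4.5}$$
For small real $w=\bar w$ and $|\xi|\le\xi_0$, Lemma A.2(ii) gives
$$\|e^{-t(H-w-i\xi\bar V)}\|_{\infty\to\infty}\le C\exp\{t(Q(w)+C\|w\|_\infty^3-c\xi^2)\}.\tag{4.6}$$

For (i), apply (4.6) with $w=0$ to one path, and the bound $e^{-TH}1\le C(\psi+e^{-cT})$ to the others.

For (ii), note that $v\cdot\widehat Y=\sum_j\tilde L_j(w)$, where $w=(pT)^{-1/2}\sum_kv_kf_k/\sqrt{s_k}$ and $pTQ(w)=|v|^2/2$. So, for $|v|\le\delta\sqrt T$,
$$\sqrt T\,\mathbf E_z[e^{v\cdot\widehat Y};\Sigma\in I]\le C\exp\{(\tfrac12+C_n\delta)|v|^2\}.$$
Apply Chebyshev's inequality in the directions of a fine finite net of the unit sphere.

For (iii), use (4.2) and (4.3) to write $U-U_n$ as a sum of multilinear terms. In each term, choose one of the measures $\tilde L_j$ and split it into its parts over $[0,T/2]$ and $[T/2,T]$. Each resulting term $X$ does not involve one half of the path $W_j$.

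Apply the Markov property to $W_j$ at time $T/2$, and (4.6) to the unused half. If the unused half is the first, integrate out everything else beforehand, which leaves a bounded function of $W_j(T/2)$. In both cases $|\mathbf E_zX^me^{i\xi\Sigma}|$ is at most $Ce^{-c\xi^2T}$ times the supremum, over starting points, of the tilted $m$th moment of $X$.

By (3.1) and Lemma 4.1, the $m$th root of that moment is at most $Cm(m/T)^{|J|/2-1}$ for a term with $|J|\ge3$. For a term from (4.3) it is at most $Cm(\omega_n+m/T)$. Conclude with (4.5) and Minkowski's inequality. □

**5. The Laplace approximation.** For $\delta>0$ define
$$\mathcal E=\{\Sigma+U\ge0,\quad\Sigma\ge-\delta T,\quad|\bar Y_k|\le1\text{ for }1\le k\le d\}.$$

PROPOSITION 5.1. *For every sufficiently small* $\delta>0$,
$$\int_{\mathbb R^d}\mathbb P_z(\mathcal E)\,dz\sim\|\psi\|_1^p\|\psi\|_p^p\,\Theta\,T^{-1/2}e^{-\gamma T},$$
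*where*
$$\Theta=\Big(\frac{2(p-1)}\pi\Big)^{d/2}\Big(\frac{p-1}p\Big)^a\Big(\frac{p-a}{2\pi p\gamma\,\tau^{p-1}\mathcal D}\Big)^{1/2}.$$

PROOF. By (4.1), $\mathbb P_z(\mathcal E)=T^{-1/2}e^{-\gamma T}\Xi_T(z)$, where $\Xi_T(z)=\sqrt T\,\mathbf E_z[e^{-\Sigma};\mathcal E]$.

*Step 1: a uniform bound.* Put $\varrho=(p-1)s_{d+1}$. Since $\mu_{d+1}>2p-1$, we have $\varrho<1$. Fix $\varepsilon>0$ with $(1-\varepsilon)(1-2\varepsilon)>\varrho$. Let $l$ be an integer with $1\le l\le\delta T+1$, and let $I=[-l,-l+1]$. Apply Lemma 4.2(iii) with $m\in\{l,l+1\}$. For $n$ large and fixed, and $\delta$ small, it gives
$$\sqrt T\,\mathbf P_z\{|U-U_n|\ge\varepsilon l,\ \Sigma\in I\}\le Ce^{-2l}.$$
On the rest of $\mathcal E\cap\{\Sigma\in I\}$ we have $\bar Y_0^2\le C\delta l$, and hence
$$(1-\varepsilon)l-1\le U_n\le\frac{p-1}2\sum_{k=0}^n\bar Y_k^2\le C\delta l+C+\frac\varrho2|\widehat Y|^2.$$
For small $\delta$ this forces $\varrho|\widehat Y|^2/2\ge(1-2\varepsilon)l-C$. By Lemma 4.2(ii),
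$$\sqrt T\,\mathbf P_z(\mathcal E\cap\{\Sigma\in I\})\le Ce^{-(1+c)l}.$$
Take a weighted geometric mean of this bound and Lemma 4.2(i), and sum over $l$. For positive $\Sigma$ use Lemma 4.2(i) alone. We obtain, for all $M\ge0$,
$$\sqrt T\,\mathbf E_z[e^{-\Sigma};\mathcal E,\ |\Sigma|\ge M]\le Ce^{-cM}(\psi(z)+e^{-cT})^c.\tag{5.1}$$

For small $\delta$, the condition $\Sigma\ge-\delta T$ requires some path to visit a fixed ball. Hence $\int_{|z|>T^2}\mathbb P_z(\mathcal E)dz\le e^{-cT^3}$. By (5.1) and dominated convergence, it now suffices to prove that, for each $z$,
$$\Xi_T(z)\to\|\psi\|_1^p\psi(z)^p\,\Theta.\tag{5.2}$$

*Step 2: a local limit theorem.* Let $G_{j,k}$ ($1\le j\le p$, $k\ge1$) be independent centered normal variables with variances $s_k$. Put
$$G_{j,0}=-\sum_{k\ge1}c_kG_{j,k},\qquad c_k=\sqrt\beta\langle\psi,u_k\rangle.$$
For $k,l\ge1$ we have $\langle\bar f_l\psi,u_k\rangle=\delta_{kl}$ and $\langle\bar f_0\psi,u_k\rangle=-c_k$. So $\sum_kv_kG_{j,k}$ has variance $2Q(\sum_kv_k\bar f_k)$.

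Fix $n>d$ and write $Y=(Y_{j,k})_{k\le n}$, $G=(G_{j,k})_{k\le n}$. By Lemma A.2(ii),
$$\mathbf E_ze^{i\xi\Sigma/\sqrt T+iv\cdot Y}\to\|\psi\|_1^p\psi(z)^p\,\mathbb Ee^{i\xi\sqrt{p\beta}\,\bar G_0+iv\cdot G}.$$
The same lemma bounds $|\mathbf E_ze^{i\xi\Sigma+iv\cdot Y}|$ by $C_ve^{-c\xi^2T}$ for $|\xi|\le\xi_0$. By Lemma A.2(iii), this quantity is exponentially small for $\xi$ in compact sets not containing $0$.

Let $\nu_n$ be the law of $G$ given $\bar G_0=0$, multiplied by the density of $\sqrt{p\beta}\,\bar G_0$ at $0$. Let $h>0$ be integrable, with compactly supported Fourier transform. Fourier inversion gives
$$\sqrt T\,\mathbf E_z\big[h(\Sigma)e^{is\Sigma+iv\cdot Y}\big]\to\|\psi\|_1^p\psi(z)^p\iint h(x)e^{isx+iv\cdot y}\,dx\,\nu_n(dy).$$
By Lévy's continuity theorem,
$$\sqrt T\,\mathbf E_zf(\Sigma,Y)\to\|\psi\|_1^p\psi(z)^p\iint f(x,y)\,dx\,\nu_n(dy)\tag{5.3}$$
for every bounded, almost everywhere continuous $f$ that vanishes for large $|x|$.

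*Step 3: the Gaussian integral.* Regard $U_n$ as a function of $y$, and let $B=\{|\bar y_k|\le1,\ 1\le k\le d\}$. We claim that, for some $c>0$,
$$\int_Be^{U_n}d\nu_n\to\Theta,\qquad\sup_n\int_Be^{(1+c)U_n}d\nu_n<\infty.\tag{5.4}$$
An orthogonal change in the index $j$ produces independent copies $\bar G,G^{(2)},\dots,G^{(p)}$ of $(G_{1,k})_k$, in terms of which
$$U_n=\frac{p-1}2\sum_{k\le n}\bar G_k^2-\frac12\sum_{i=2}^p\sum_{k\le n}(G_k^{(i)})^2.$$
The integral therefore factors, as follows.

Each $G^{(i)}$ contributes $(1+\tau_n)^{-1/2}\prod_{k=1}^n(1+s_k)^{-1/2}$, where
$$\tau_n=\sum_{1\le k\le n}\frac{c_k^2s_k}{1+s_k}+\sum_{k>n}c_k^2s_k.$$
For $1\le k\le d$ we have $c_k=0$ and $s_k=1/(p-1)$. So each such $\bar G_k$ contributes $(2(p-1)/\pi)^{1/2}$. The remaining coordinates of $\bar G$ contribute $(2\pi p\beta\sigma_n^2)^{-1/2}\prod_{d<k\le n}(1-(p-1)s_k)^{-1/2}$, where
$$\sigma_n^2=\sum_{d<k\le n}\frac{c_k^2s_k}{1-(p-1)s_k}+\sum_{k>n}c_k^2s_k.$$

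By Lemma A.1(iii), $1+\tau_n\to\tau$ and $\sigma_n^2\to a/(p-a)$. Also $\prod_{k=1}^d(1+s_k)^{-(p-1)/2}=((p-1)/p)^a$. This proves the first claim in (5.4). The same computation with $(1+c)U_n$ proves the second, provided $(1+c)\varrho<1$: the first-order terms of the two products still cancel, and $\sum s_k^2<\infty$.

*Step 4: proof of* (5.2). By (5.1), the part of $\Xi_T(z)$ with $|\Sigma|>M$ is at most $Ce^{-cM}$. By Lemma 4.2(iii) with $m=2$, the part with $|\Sigma|\le M$ and $|U-U_n|>\varepsilon$ has upper limit at most $C_M\omega_n^2/\varepsilon^2$. Elsewhere, the event $\{\Sigma+U\ge0\}$ lies between the two events $\{\Sigma+U_n\ge\pm\varepsilon\}$, to which (5.3) applies. Moreover,
$$\Big|\int_{-M}^Me^{-x}1_{\{x\ge-u\}}dx-e^u\Big|\le e^{-M}+e^u1_{\{u>M\}}.$$
Let $T\to\infty$, $n\to\infty$, $\varepsilon\to0$ and $M\to\infty$, in this order. Then (5.4) gives (5.2). □

**6. Proof of Theorem 2.1.** Consider the random set
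$$\mathcal Z=\Big\{z:\ \Phi_T(z)\ge\beta-\frac\delta p,\quad\max_k|\partial_k\Phi_T(z)|\le\frac{2(p-1)N}{\sqrt{pT}}\Big\}.$$
For $1\le k\le d$ we have $f_k=\partial_kV/(2(p-1)N)$. Hence the event $\{\alpha_T\ge T^p,\ z\in\mathcal Z\}$ says exactly that the paths $W_j-z$ satisfy $\mathcal E$. By Fubini's theorem,
$$\mathbb E[|\mathcal Z|;\alpha_T\ge T^p]=\int\mathbb P_z(\mathcal E)\,dz.\tag{6.1}$$
Since $\|\Phi_T\|_1=\|V\|_1$, the volume $|\mathcal Z|$ is always bounded by a constant.

By Hölder's inequality, $\Phi$ attains its maximum $\beta$ only at $0$, and it vanishes at infinity. Integration by parts gives $\nabla^2\Phi(0)=-4(p-1)N^2\,\mathrm{Id}$. Take $\delta$ so small that $\{\Phi\ge\beta-2\delta/p\}$ lies in a ball $B_0$ about $0$ on which $\Phi$ is uniformly concave.

Let $\eta$ be small, and suppose that $\mathcal G_\eta$ occurs with shift $z_0$. Then $\mathcal Z\subset z_0+B_0$. On this ball $\nabla\Phi_T$ is injective, and its image contains a fixed neighborhood of $0$. The points of the ball where $|\nabla\Phi_T|=O(T^{-1/2})$ lie within $O(\eta+T^{-1/2})$ of $z_0$. At these points the condition $\Phi_T\ge\beta-\delta/p$ holds automatically, and $\nabla^2\Phi_T=\nabla^2\Phi(0)+O(\eta+T^{-1/2})$. A change of variables gives
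$$|\mathcal Z|=(N\sqrt{pT})^{-d}\big(1+O(\eta+T^{-1/2})\big)\qquad\text{on }\mathcal G_\eta.$$

By Proposition 3.2, the left side of (6.1) equals
$$(N\sqrt{pT})^{-d}\big(1+O(\eta+T^{-1/2})\big)\,\mathbb P\{\alpha_T\ge T^p\}+O(e^{-(\gamma+c_\eta)T}).$$
Apply Proposition 5.1, let $T\to\infty$, and then let $\eta\to0$. We obtain the theorem with $K=(N\sqrt p)^d\|\psi\|_1^p\|\psi\|_p^p\,\Theta$, which is the stated value. □

**7. Random walks.** Suppose that the walks and the Brownian motions are defined on one space, and put
$$\Delta_n=\max_j\sup_{s\le n}|S_j(\lceil s\rceil)-\Gamma^{1/2}W_j(s)|.$$

LEMMA 7.1. *For each* $\eta\in(0,1/2)$ *there is* $c>0$ *such that, for large* $n$,
$$\mathbb P\{|(Z_n^S)^a-Z_n^a|>n^{-c},\ \Delta_n\le n^{1/2-\eta}\}\le e^{-n^c}.$$

PROOF. Let $n^{-1/2}\le\varepsilon\le1$ and $r=\varepsilon\sqrt n$. Let $h(x)$ be the mass that the image of $\rho_r(y)dy$ under $\Gamma^{1/2}$ gives to $x+[0,1)^d$. With $l_j$ the local time of $S_j$ up to time $n$, put $I_n^r=\sum_x\prod_j(l_j*h)(x)$. We first show that, for even $m$,
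$$\|I_n-I_n^r\|_{L^m}\le C(\log n)^p\varepsilon^{\theta/2}m^pn^{p-a}.\tag{7.1}$$

Let $\chi$ be the characteristic function of $S(1)$; it is real. Order the $m$ times, breaking ties by index. The Fourier transform of the $m$-point function of $l_j$ is then
$$\sum_\sigma\frac1{2\pi i}\oint_{|z|=1-1/n}\frac{z^{-n-1}}{1-z}\prod_{k=1}^m\frac{(z\chi(\zeta_k))^{e_k}}{1-z\chi(\zeta_k)}\,dz,$$
where $e_k\in\{0,1\}$ depends on $\sigma$, and $\zeta_k$ is as in Lemma 3.1.

Let $\zeta_z=0$ if $\operatorname{Re}z\ge0$, and let $\zeta_z$ be a minimizer of $\chi$ otherwise. With distances measured on the torus,
$$|1-z\chi(\zeta)|\ge c(n^{-1}+|\zeta-\zeta_z|^2).$$
This follows from $1-\chi(\zeta)\ge c|\zeta|^2$, together with the fact that either $\min\chi>-1$ or $\chi(\cdot+\zeta_z)=-\chi$ at a minimizer. For $k<m$,
$$|1-\hat h(\zeta_k-\zeta_{k+1})|\le C\varepsilon^\theta(1+\sqrt n|\zeta_k-\zeta_z|)^\theta(1+\sqrt n|\zeta_{k+1}-\zeta_z|)^\theta,$$
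and the last multiplier is at most $2$. Also $\oint|dz|/|1-z|\le C\log n$.

By the Hausdorff–Young inequality, the $m$-point function of $l_j-l_j*h$ has $\ell^p$ norm at most $(\log n)\,m!\,\varepsilon^{\theta(m-1)}(Cn^{1-a/p})^m$. For $l_j$ the same bound holds without the power of $\varepsilon$. Telescoping and (3.1) give (7.1).

By Lemma 3.1 and scaling, $\|\alpha_n-\alpha_n^r\|_{L^m}\le C\varepsilon^\theta m^pn^{p-a}$. Now compare $(l_j*h)(\lfloor x\rfloor)$ with the smoothed occupation density of $\Gamma^{1/2}W_j$. Both have mass $n$ and are at most $Cnr^{-d}$, and they differ by at most $Cnr^{-d-1}(\Delta_n+1)$. Hence
$$|I_n^r-\det(\Gamma)^{-(p-1)/2}\alpha_n^r|\le Cn^{p-a}\varepsilon^{-2a-1}(\Delta_n+1)/\sqrt n.$$
Take $\varepsilon=n^{-\eta/(2a+2)}$ and $m\approx n^c$ with $c$ small, and apply Chebyshev's inequality. □

PROOF OF THEOREM 2.2. By Zaitsev (1998), for each $n\ge2$ there is a coupling with
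$$\mathbb E\exp\Big\{c\max_{k\le n}|S(k)-\Gamma^{1/2}W(k)|\Big\}\le n^C.$$
So $\mathbb P\{\Delta_n>n^{1/4}\}\le e^{-cn^{1/4}}$ for large $n$. If $c_0$ is small, Lemma 7.1 places $\mathbb P\{Z_n^S\ge b_n\}$ between the two probabilities $\mathbb P\{Z_n\ge b_n\pm n^{-c_0}\}$, up to an error $O(e^{-n^c})=o(e^{-\gamma b_n})$. Apply Theorem 2.1. □

**8. The integral test.** Put $\Psi(T)=T^{(d-1)/2}e^{-\gamma T}$, so that $\mathbb P\{Z_t\ge T\}\sim K\Psi(T)$.

LEMMA 8.1. *For large* $T$ *and all* $u\ge1$,
$$\mathbb P\{Z_T\ge T,\ Z_{T+u}\ge T\}\le C(u\wedge T)^{-2}\Psi(T).$$

PROOF. Put $v=u\wedge T$ and $x=u/T$, and fix a small $\varepsilon>0$. By Theorem 2.1, $\mathbb P\{Z_T\ge T+\varepsilon v\}\le Ce^{-\gamma\varepsilon v}\Psi(T)$. Off this event, $Z_{T+u}\ge T$ implies
$$\alpha_{T+u}-\alpha_T\ge cT^pg(x),$$
where $g(x)=x$ for $x\le1$ and $g(x)=x^{p-a}$ for $x\ge1$.

Write this increment as $\sum_{J\ne\emptyset}X_J$. In $X_J$, the paths with $j\in J$ run over $[T,T+u]$ and the others over $[0,T]$. Fix an even $r\ge2p/a$, let $k=|J|$, and put $\mathcal M_J=\mathbb E[X_J^r\mid\mathcal F_T]$, where $\mathcal F_T$ is generated by the paths up to time $T$. Given $(W_j(T))_{j\in J}$, the $m$th moment of $\mathcal M_J$ is the integral of a product of $p$ functions of $rm$ variables. For $j\in J$ the factor is the $m$th tensor power of an $r$-point function with horizon $u$. For $j\notin J$ it is the $rm$-point function with horizon $T$. By Hölder's inequality and (3.2),
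$$\mathbb E\mathcal M_J^m\le\big(C_ru^{r(1-a/p)}\big)^{km}\big((rm)!\,C^{rm}e^T\big)^{p-k}.$$

Take $m=\lceil T\rceil$. Outside an $\mathcal F_T$-measurable event of probability $e^{-2\gamma T}$,
$$\mathcal M_J^{1/r}\le Cu^{k(1-a/p)}T^{p-k}\le CT^pg(x)\,v^{-a/p}.$$
There, the conditional probability of the required increment is at most $Cv^{-2}$. Integrate over $\{Z_T\ge T\}$. □

PROOF OF THEOREM 2.3. Let $\phi_1=(2\gamma)^{-1}\log\log t$ and $\phi_2=4\phi_1$. Then $\mathcal J(\phi_2)$ converges at infinity, while a nondecreasing function that is at most $\phi_1$ at arbitrarily large times has $\mathcal J=\infty$. So truncating $\phi$ between $\phi_1$ and $\phi_2$ does not affect convergence of $\mathcal J$. It suffices to treat the case $\phi_1\le\phi\le\phi_2$, since the convergent case for $\phi_2$ disposes of the times when $\phi>\phi_2$.

Following Erdős (1942), put $t_n=\lfloor e^{n/\log n}\rfloor$ and $T_n=\phi(t_n)$. Then $T_n\asymp\log n$ and $\log(t_{n+1}/t_n)\sim1/\log n$. Hence $\mathcal J(\phi)<\infty$ if and only if $\sum_n\Psi(T_n)<\infty$.

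Suppose that the series converges. If $Z_t\ge\phi(t)$ for some $t\in[t_n,t_{n+1}]$, monotonicity of $\alpha_t$ gives $Z_{t_{n+1}}\ge T_n-C$. Theorem 2.1 and the Borel–Cantelli lemma finish this case.

Suppose that it diverges, and put $A_n=\{Z_{t_n}\ge T_n\}$. Fix a large $L$. Call a pair $m<n$ *near* if $t_n/t_m\le T_n^L$. For such a pair, $n-m\le C\log m\log\log m$ and $u:=T_m(t_n/t_m-1)\ge c(n-m)$. By scaling and Lemma 8.1,
$$\sum_{n:\,(m,n)\text{ near}}\mathbb P(A_m\cap A_n)\le C\,\mathbb P(A_m).\tag{8.1}$$

For any other pair, write $T=T_n$, $t=t_n$ and $s=T^4t_m$. Let
$$B=\{\alpha([s,t]^p)\ge t^{p-a}(T-1/T)^a\}.$$
By Theorem 2.1, $\mathbb P(B)\le(1+o(1))\mathbb P(A_n)$. By (3.1) and (3.2), for even $r$,
$$\|\alpha_t-\alpha([s,t]^p)\|_{L^r}\le Cr^pt^{p-a}(s/t)^{1-a/p}.$$
On $A_n\setminus B$ this difference is at least $ct^{p-a}T^{a-2}$. Taking $r\approx T$ and $L$ large, we get
$$\mathbb P(A_n\setminus B)\le e^{-3\gamma T}=o\big(\mathbb P(A_m)\mathbb P(A_n)\big).$$

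By the Markov property, $\mathbb P(A_m\cap B)=\mathbb E[f(W(t_m))g(W(s))]$, where $W=(W_1,\dots,W_p)$. Here $f$ and $g$ are the conditional probabilities of $A_m$ and $B$, and take values in $[0,1]$. The two Gaussian vectors have correlation $T^{-2}$. The hypercontractive inequality of Nelson (1973) bounds the expectation by $\|f\|_{1+T^{-2}}\|g\|_{1+T^{-2}}$. Therefore
$$\mathbb P(A_m\cap B)\le\big(\mathbb P(A_m)\mathbb P(B)\big)^{1/(1+T^{-2})}\le(1+o(1))\,\mathbb P(A_m)\mathbb P(A_n)$$
as $n\to\infty$, uniformly in $m$. Together with (8.1), this gives
$$\sum_{m,n\le M}\mathbb P(A_m\cap A_n)\le(1+o(1))\Big(\sum_{n\le M}\mathbb P(A_n)\Big)^2.$$
By the lemma of Kochen and Stone (1964), infinitely many $A_n$ occur almost surely.

Finally, consider random walks with $2+\delta$ moments. Kuelbs and Philipp (1980) provide a coupling with $\Delta_n=O(n^{1/2-c})$ almost surely. Since $Z_n=O(\log\log n)$, Lemma 7.1 and the Borel–Cantelli lemma give $Z_n^S-Z_n\to0$ almost surely. Convergence of $\mathcal J$ at infinity is unchanged when $\phi$ is replaced by $\phi\pm1$, and the times $t_n$ are integers. So the test carries over. □

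## APPENDIX

LEMMA A.1. (i) *We have* $\beta\|u\|_{2p}^2\le\langle u,\mathcal Au\rangle$ *and* $\mathcal A\psi=V\psi$. *If* $v_n\ge0$, $\|v_n\|_2=1$ *and* $\langle v_n,\mathcal Av_n\rangle-\beta\|v_n\|_{2p}^2\to0$, *then suitable translates of* $v_n$ *converge to* $\psi$ *in* $L^{2p}$.

(ii) *The* $\mu_k$ *are as described in Section 2. We may take* $u_0=\psi/\sqrt\beta$ *and* $u_k=\partial_k\psi/N$ *for* $1\le k\le d$. *The* $u_k$ *are bounded, and the* $\sqrt Vu_k$ *form an orthonormal basis of* $L^2$.

(iii) *With* $c_k=\sqrt\beta\langle\psi,u_k\rangle$,
$$\sum_{k\ge0}\frac{2c_k^2}{\mu_k+1}=\tau,\qquad\sum_{k>d}\frac{2c_k^2}{\mu_k-2p+1}=\frac a{p-a}.$$

PROOF. (i) Let $\|u\|_2=1$ and $x=\|\nabla u\|_2^2/\|\nabla\psi\|_2^2$. The Gagliardo–Nirenberg inequality gives
$$\|u\|_{2p}^2\le x^{a/p}\le\frac ap\,x+1-\frac ap,$$
which is the asserted inequality. Equality holds at $\psi$, and $\mathcal A\psi=V\psi$ is the Euler–Lagrange equation. Minimizing sequences for $\langle u,\mathcal Au\rangle/\|u\|^2_{2p}$, normalized in $L^{2p}$, are relatively compact in $H^1$ modulo translations [Lions (1984)]. A nonnegative limit solves $\mathcal Av=\beta v^{2p-1}$, so it is a translate of $\psi$ [Kwong (1989)].

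(ii) Since $d\le3$, the Green function of $\mathcal A$ lies in $L^2$. Thus $\sqrt V\mathcal A^{-1}\sqrt V$ is a positive, injective Hilbert–Schmidt operator, and $u_k=\mu_k\mathcal A^{-1}Vu_k$ is bounded. The operator $L_+=\mathcal A-(2p-1)V$ has kernel spanned by $\partial_1\psi,\dots,\partial_d\psi$, and it is nonnegative on $(V\psi)^\perp$ [Chang, Gustafson, Nakanishi and Tsai (2007), Lemmas 2.1 and 2.2]. This gives the ordering of the $\mu_k$.

(iii) The $u_k$ form an orthogonal basis of $H^1$ for the form of $\mathcal A$. Expanding $(\mathcal A+V)^{-1}\psi$ in this basis gives the first identity. For the second, put $v=(2\lambda)^{-1}(\psi/(p-1)+x\cdot\nabla\psi)$. Differentiating the scaling family of $\psi$ gives $L_+v=-\psi$, and $\langle v,\psi\rangle=(1-a)/(2\lambda(p-1))$. Expand $v$ in the same basis, using $c_0=1$ and $c_1=\dots=c_d=0$:
$$-\frac1{p-1}+\sum_{k>d}\frac{2c_k^2}{\mu_k-2p+1}=-2\beta\langle v,\psi\rangle=\frac{\beta(a-1)}{\lambda(p-1)}.$$
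Now use $\beta/\lambda=p/(p-a)$. □

For bounded complex $w$ with $\int w\psi^2=0$, put
$$Q(w)=\int w\psi\,H^{-1}(w\psi)=\sum_{k\ge1}\frac{(\int w\psi u_k)^2}{\mu_k-1}.$$

LEMMA A.2. *Let* $R_t=e^{-tH}-\psi\otimes\psi$.

(i) *There are* $\theta>0$ *and* $b(t)=Ct^{-\vartheta}e^{-ct}$ *with* $0<\vartheta<1$ *such that, for* $1\le q\le p$,
$$\|R_t(y,\cdot)\|_q\le b(t),\qquad\|R_t(y,\cdot)-R_t(y',\cdot)\|_q\le b(t)|y-y'|^\theta.$$

(ii) *If* $w=\bar w$ *and* $\|w\|_\infty$ *is small, then*
$$\|e^{-t(H-w)}\|_{\infty\to\infty}\le C\exp\{t\operatorname{Re}Q(w)+Ct\|w\|_\infty^3\}.$$
*If* $w_t=\bar w_t$ *and* $\sqrt t\,w_t\to w$ *uniformly, then* $e^{-t(H-w_t)}1\to e^{Q(w)}\|\psi\|_1\psi$ *uniformly.*

(iii) *For* $\xi$ *in a compact subset of* $\mathbb R\setminus\{0\}$ *and* $\|w\|_\infty$ *small,* $|e^{-t(H-i\xi V-w)}1(y)|\le C_ye^{-ct}$.

PROOF. (i) The operator $H$ has the simple ground state $\psi$ and essential spectrum $[\lambda,\infty)$, so it has a spectral gap. Its kernel satisfies $e^{-tH}(y,x)\le e^{Ct}p_t(y-x)$. This gives $\|R_t(y,\cdot)\|_q\le Ct^{-a/p}$ for $t\le2$.

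For $t\ge2$, the gap and the identity $R_t=e^{-H}R_{t-2}e^{-H}$ give $|R_t(y,x)|\le Ce^{-ct}$. The kernel bound and the decay of $\psi$ give $|R_t(y,x)|\le Ce^{Ct-c|y-x|}$. A weighted geometric mean of the two yields $|R_t(y,x)|\le Ce^{-ct-c|y-x|}$.

By Duhamel's formula, $\|e^{-sH}\|_{L^\infty\to C^\theta}\le Cs^{-\theta/2}$ for $s\le1$. Write $R_t=e^{-sH}R_{t-s}$ with $s=\min(t/2,1)$. Duality gives the second bound, with $\vartheta=a/p+\theta/2$ and $\theta$ small.

(ii) By (i), the operator $e^{-H}$ on $L^\infty$ has the simple eigenvalue $1$, and the rest of its spectrum lies in a smaller disc. The map $w\mapsto e^{-(H-w)}$ is analytic. So analytic perturbation theory gives
$$e^{-t(H-w)}=e^{t\mu(w)}P_w+O(e^{-ct}),\qquad P_w=\psi\otimes\psi+O(\|w\|_\infty).$$
The perturbed $L^2$ eigenfunction is bounded, so $\mu(w)$ is also the perturbed eigenvalue of $w-H$ on $L^2$. The Rayleigh–Schrödinger expansion gives $\mu(w)=Q(w)+O(\|w\|_\infty^3)$. Both assertions follow.

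(iii) Along a Brownian bridge, $\int_0^1V$ is a nonconstant continuous functional of the path. So for $\xi\neq0$ the kernel of $e^{-(H-i\xi V)}$ is strictly smaller in modulus than that of $e^{-H}$. If unit vectors $v_n$ satisfied $\|e^{-(H-i\xi V)}v_n\|_2\to1$, the gap would force $|v_n|\to\psi$, contradicting this strict inequality. Thus the $L^2$ operator norm is less than $1$. By continuity it is at most $e^{-c}$, uniformly for the stated $\xi$ and $w$.

Split the function $1$ at $|x|=t^2$. The inner part contributes at most $Ct^de^{-ct}$, because one unit of time maps $L^2$ to $L^\infty$. The outer part contributes at most $e^{Ct}\mathbb P_y\{|W_1(t)|>t^2\}$. □
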